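\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sL}{\mathsf{L}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coeff}{coeff}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Expanding self-maps of log Calabi--Yau pairs}
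\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\Delta)$ be a log Calabi--Yau pair with a rational self-map $f$ that is log \'etale and finite in codimension one and has dominant topological degree. A polarized endomorphism of the pair is an example. We prove that $(X,\Delta)$ is the quotient, by a group of bounded order, of an equivariant compactification of a torus bundle over an abelian variety, and that $f$ lifts to an affine map of the bundle. This removes three hypotheses from a theorem of Moraga, Y\'a\~nez, and Yeong: $X$ need not be of Fano type, $\Delta$ need not be reduced, and $f$ need not be a morphism.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An endomorphism $f$ of a projective variety is \emph{polarized} if $f^*H\sim qH$ with $H$ ample and $q\geq 2$. It is \emph{int-amplified} if $f^*H-H$ is ample for some ample $H$. The basic examples are the power maps of toric varieties and the multiplication maps of abelian varieties. A folklore conjecture predicts that every variety of klt type with such an endomorphism is a finite quotient of a toric fibration over an abelian variety.

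More is known when $f$ preserves a log Calabi--Yau structure, meaning that $f^*(K_X+\Delta)=K_X+\Delta$. Moraga, Y\'a\~nez, and Yeong proved that if $X$ is of Fano type and $\Delta$ is reduced, then $(X,\Delta)$ is a finite quotient of a toric pair~\cite[Theorem 1]{MYY24a}. The smooth case goes back to~\cite{HN11,MZ19}, and klt pairs are treated in~\cite{Men20,Yos21}. Meng and Zhong dealt with reduced boundaries on $\qq$-factorial klt varieties~\cite[Theorem 1.5]{MZ24}. The closest result to ours is~\cite{MYY24b}. There, $(X,\Delta)$ is shown to be a finite quotient of a toric fibration over an abelian variety if it is dlt, and to become one after a birational modification if $X$ is of klt type. An example in the same paper shows that the modification cannot be avoided. For smooth varieties with Galois endomorphisms, see~\cite{JL26}.

These results restrict the singularities of $X$, and they require $f$ to be a morphism. The second condition already excludes many isogenies of $\mathbb{G}_m^2$ (Example~\ref{ex:monomial}). In this article we drop both conditions, and we describe $(X,\Delta)$ itself rather than a modification of it.

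We work with \emph{pseudo-endomorphisms} of $(X,\Delta)$. These are the dominant rational self-maps that, in codimension one, behave like finite crepant endomorphisms of $X\setminus\lfloor\Delta\rfloor$ (Definition~\ref{def:pseudo}). They may blow up or contract anything over $\lfloor\Delta\rfloor$. We call a dominant rational self-map $f$ of an $n$-dimensional variety \emph{expanding} if it has dominant topological degree, that is, if $\deg f$ is larger than the dynamical degree $\lambda_{n-1}(f)$. Every int-amplified endomorphism of a pair is an expanding pseudo-endomorphism.

A \emph{torus bundle} is a principal bundle $P\to A$ under a torus $\TT=\mathbb{G}_m^k$ over an abelian variety $A$. An endomorphism $\phi$ of $P$ is \emph{affine} if $\phi(tx)=\phi_\TT(t)\phi(x)$ for an isogeny $\phi_\TT$ of $\TT$, and the induced self-map of $A$ is an isogeny followed by a translation. Our main result is the following.

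\begin{introthm}\label{thm1}
Let $X$ be a normal projective variety of dimension $n$, let $\Delta$ be an $\rr$-divisor, and let $f$ be an expanding pseudo-endomorphism of $(X,\Delta)$. Assume that $f$ is a morphism, or that $K_X+\Delta$ is $\rr$-Cartier and numerically trivial. Then $(X,\Delta)$ is a log Calabi--Yau pair with standard coefficients, and there is a crepant finite Galois cover $(Y,B)\to(X,\Delta)$, with group $G$, such that:
\begin{enumerate}
\item $Y$ is a normal $\TT$-equivariant compactification of a torus bundle $P\to A$, and $B$ is the sum of the prime divisors in $Y\setminus P$.
\item Every pseudo-endomorphism of $(X,\Delta)$ lifts to an affine endomorphism of $P$. The group $G$ acts on $P$ by affine automorphisms, and faithfully on $H_1(\TT,\zz)\oplus H_1(A,\zz)$. In particular, $|G|\leq 3^{4n^2}$.
\item The normalized graph of $Y\dashrightarrow A$ is the bundle $P\times^\TT F$ for a projective toric variety $F$. It equals $Y$ if $Y$ is of klt type.
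\item If $X$ is of Fano type and $\Delta$ is reduced, then $A$ is a point and $(Y,B)$ is a toric pair.
\end{enumerate}
\end{introthm}

For polarized $f$, part (4) is~\cite[Theorem 1]{MYY24a}, and part (3) gives the toric fibrations of~\cite{MYY24b}. Even in these cases, part (2) adds that no iteration is needed and that the degree of the cover is bounded in terms of $n$. Principal bundles over abelian varieties also serve as models for polarized endomorphisms in the work of Ji, Song, and Xie on exceptional maps~\cite{JSX26}.

We deduce Theorem~\ref{thm1} from a birational statement with no hypothesis on the pair.

\begin{introthm}\label{thm2}
Let $X$ be a normal projective variety and $\Delta$ an $\rr$-divisor. Assume that $(X,\Delta)$ has an expanding pseudo-endomorphism. Then $\Delta$ has standard coefficients, and $X\setminus\lfloor\Delta\rfloor$ is isomorphic in codimension one to $P/G$, where $P$ is a torus bundle and $G$ is a finite group. The fractional part of $\Delta$ is the orbifold branch divisor of $P\to P/G$, and Theorem~\ref{thm1}(2) holds.
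\end{introthm}

A special case is an algebraic analogue of the theorem of Shub and Gromov on expanding maps of compact manifolds~\cite{Gro81}. It assumes neither compactness nor metric expansion.

\begin{introcor}\label{cor3}
Let $U$ be a smooth quasi-projective variety with an expanding finite \'etale endomorphism $f$. Then $U$ is the quotient of a torus bundle $P$ by a free action of a finite group, and $f$ lifts to an affine endomorphism of $P$.
\end{introcor}

Example~\ref{ex:sharp} shows that both conditions on $f$ are needed. We do not prove the folklore conjecture for endomorphisms that preserve no boundary. In~\cite[\S 6]{MYY24a} it is asked whether a variety with a polarized endomorphism always has one that preserves a log Calabi--Yau structure. In Example~\ref{ex:ico} we use Theorem~\ref{thm2} to give a negative answer.

\subsection{Sketch of the proof}
Since $f$ is only rational, no equivariant minimal model program is available. We use instead that the normalized push-forwards $(\deg f)^{-m}f^m_*$ tend to zero on divisor classes. Applied to $K_X+\Delta$ on a log resolution, this shows that $K_X+\Delta$ has numerical dimension zero. We obtain an invariant pluricanonical form and, after an index one cover, a minimal model $(X',D')$ with $K_{X'}+D'\sim0$.

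The pull-back of $\Omega^{[1]}_{X'}(\log D')$ by $f^m$ becomes globally generated in codimension one after a twist whose normalized degree tends to zero. This forces the sheaf to be semistable with vanishing second Chern class, hence flat on a cover. A theorem of Druel and Lo Bianco then produces a torus bundle. We make this cover canonical, so that all pseudo-endomorphisms lift. Finally, we recover $Y$ from its section ring, which is a sum of complete linear systems on $A$.

For morphisms, flatness of the (logarithmic) cotangent sheaf is the strategy of~\cite{NZ10,HN11,MZ19,Men20}, and positivity of tangent sheaves is derived from the dynamics in~\cite{MaZ26}. The argument for standard coefficients follows~\cite{Yos21,MYY24b}. Lifting maps by counting covers of bounded degree is taken from~\cite{MYY24a}.

\section{Preliminaries}

We work over $\cc$. A \emph{pair} $(X,\Delta)$ is a normal projective variety of dimension $n\geq 1$ with an arbitrary $\rr$-divisor. It is \emph{log Calabi--Yau} if $\Delta\geq0$, $K_X+\Delta\sim_\qq0$, and it is log canonical. The \emph{standard coefficients} are $1$ and the numbers $1-1/m$ with $m\in\zz_{>0}$. A finite surjective morphism $h\colon(Z,\Gamma)\to(X,\Delta)$ is \emph{crepant} if its ramification divisor is $h^*\Delta-\Gamma$. This is the meaning of $K_Z+\Gamma=h^*(K_X+\Delta)$. We write $a_E(X,\Delta)$ for log discrepancies.

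We identify prime divisors over $X$ with their valuations. Let $h\colon Z\dashrightarrow X$ be dominant and generically finite. For a prime divisor $E$ over $Z$, there are a prime divisor $h[E]$ over $X$ and an integer $e_h(E)\geq1$ with
\[
\ord_E\circ h^*=e_h(E)\ord_{h[E]}.
\]
We call $E$ a \emph{preimage} of $h[E]$. Every prime divisor over $X$ has a finite nonempty set of preimages. For a nonzero rational $r$-canonical form $\eta$, put $\ell_E(\eta):=1+\frac1r\ord_E(\eta)$. The Riemann--Hurwitz formula reads
\begin{equation}\label{eq:RH}
\ell_E(h^*\eta)=e_h(E)\,\ell_{h[E]}(\eta).
\end{equation}

\begin{definition}\label{def:pseudo}
The \emph{weight} of a prime divisor $E$ over a pair $(X,\Delta)$ is
\[
w(E):=\begin{cases}1-\coeff_E(\Delta)&\text{if $E$ is a divisor on $X$,}\\ 0&\text{if $E$ is exceptional over $X$.}\end{cases}
\]
We say that $E$ is \emph{interior} if $w(E)\neq0$. A dominant generically finite rational map $h\colon(Z,\Gamma)\dashrightarrow(X,\Delta)$ is a \emph{pseudo-cover} if
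\[
w(E)=e_h(E)\,w(h[E])\qquad\text{for every prime divisor $E$ over $Z$.}
\]
A birational pseudo-cover is a \emph{pseudo-isomorphism}. A pseudo-cover from a pair to itself is a \emph{pseudo-endomorphism}.
\end{definition}

Crepant finite morphisms are pseudo-covers. So is any rational map that restricts to a crepant finite morphism between the complements of the divisors of coefficient one. If two of $h$, $h'$, and $h\circ h'$ are pseudo-covers, then so is the third.

We always equip a resolution of $X$ with the strict transform of $\Delta$ plus the reduced exceptional divisor. It is then pseudo-isomorphic to $(X,\Delta)$. We regard a smooth quasi-projective variety $V$ as a pair by compactifying it with a reduced boundary divisor. Thus $w(E)=1$ for divisors on $V$, and $w(E)=0$ for all others.

Let $f$ be a dominant rational self-map of $X$ of degree $d$. Choose a resolution $b\colon Z\to X$ such that $g:=f^m\circ b$ is a morphism. For $H$ ample, the limit
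\[
\lambda_{n-1}(f):=\lim_{m\to\infty}\big((g^*H)^{n-1}\cdot b^*H\big)^{1/m}
\]
exists and does not depend on $H$. It is unchanged by birational conjugation and by lifting $f$ to a generically finite cover~\cite{DS05,DN11,Dan20}. The map $f$ is \emph{expanding} if $\lambda_{n-1}(f)<d$. If $f$ is an int-amplified morphism, then $f^*H-cH$ is ample for some ample $H$ and some $c>1$. Hence $(f^{m*}H)^{n-1}\cdot H\leq c^{-m}d^mH^n$, so $f$ is expanding.

\begin{lemma}\label{lem:exp}
Let $f$ be an expanding rational self-map of $X$ of degree $d$.
\begin{enumerate}
\item If $X$ is smooth, the operators $d^{-m}f^m_*:=d^{-m}g_*b^*$ on $N^1(X)_\rr$ tend to zero.
\item If a prime divisor $E$ over $X$ is its own only preimage under $f^s$ for some $s\geq 1$, then $e_{f^s}(E)>1$.
\item Suppose that $f$ restricts to a finite \'etale endomorphism of a smooth open subset $V$. If $W\subsetneq V$ is closed and $(f|_V)^{-1}(W)=W$, then $W=\emptyset$.
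\end{enumerate}
\end{lemma}

\begin{proof}
(1) These operators preserve the pseudo-effective cone. The class $H$ is in the interior of this cone, and intersection with $H^{n-1}$ is positive on its nonzero elements. So it is enough to note that $d^{-m}f^m_*H\cdot H^{n-1}\to0$.

(2) We may assume that $X$ is smooth and that $E$ lies on $X$. If $e_{f^s}(E)=1$, then $f^{sm}$ has degree $d^{sm}$ on $E$. Thus $f^{sm}_*E\geq d^{sm}E$ for all $m$, which contradicts (1).

(3) Taking preimages permutes the components of $W$. So if $W\neq\emptyset$, some component $W_0$ is its own preimage under an iterate $f^s$. Let $E$ be the divisor obtained by blowing up the generic point of $W_0$. Blowing up commutes with \'etale base change. Hence $E$ is its own only preimage and $e_{f^s}(E)=1$, which contradicts (2).
\end{proof}

\begin{lemma}\label{lem:standard}
Let $f$ be an expanding pseudo-endomorphism of $(X,\Delta)$. A finite set $\Sigma$ of interior divisors that is closed under taking preimages is empty. In particular, each interior divisor $E$ has weight $1/m_E$ for a positive integer $m_E$, so $\Delta$ has standard coefficients.
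\end{lemma}

\begin{proof}
Distinct divisors have disjoint nonempty sets of preimages, so taking preimages permutes $\Sigma$. Hence each $E\in\Sigma$ is its own only preimage under some $f^s$. From $w(E)=e_{f^s}(E)w(E)$ we get $e_{f^s}(E)=1$, which contradicts Lemma~\ref{lem:exp}(2).

Now let $\Sigma$ be the set of interior divisors whose weight is not of the form $1/m$. Its elements are components of $\Delta$. It is closed under taking preimages, since $w(E)=1/m$ implies $w(f[E])=1/(me_f(E))$.
\end{proof}

Let $p\colon P\to A$ be a torus bundle. Since $\pi_2(A)=0$, the group $\pi_1(P)$ is a central extension of $\pi_1(A)$ by $\pi_1(\TT)$. In particular, it is finitely generated and nilpotent.

\begin{lemma}\label{lem:bundle}
Let $p\colon P\to A$ be a torus bundle.
\begin{enumerate}
\item Every connected finite \'etale cover of $P$ is a torus bundle.
\item Every pseudo-endomorphism of $P$ is an affine endomorphism. In particular, it is finite and \'etale.
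\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let the cover $P'$ correspond to $\Pi\leqslant\pi_1(P)$. Let $A'\to A$ and $\TT'\to\TT$ be the isogenies given by the image of $\Pi$ in $\pi_1(A)$ and by $\Pi\cap\pi_1(\TT)$. By the lifting criterion for coverings, $P'$ maps to $A'$, and the action of $\TT$ lifts to an action of $\TT'$ on $P'$. These lifts are algebraic, being sections of finite \'etale covers. Each fiber of $P'\to A'$ is the connected cover of a fiber of $p$ given by $\Pi\cap\pi_1(\TT)$. So $\TT'$ acts on it simply transitively.

(2) A pseudo-endomorphism $\phi$ sends prime divisors of $P$ to prime divisors of $P$. So it is a morphism to $P$ outside a subset of codimension at least two. The rational map $p\circ\phi$ from a smooth variety to an abelian variety is a morphism. Thus $\phi$ is a section, defined in codimension one, of a $\TT$-torsor over $P$. It extends because $\TT$ is affine.

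Morphisms from $\TT$ to $A$ are constant, so $p\circ\phi=\phi_A\circ p$ for a morphism $\phi_A$. Hence $\phi(tx)=c(t,x)\phi(x)$, where $c\colon\TT\times P\to\TT$ satisfies $c(1,x)=1$. Every unit on $\TT\times P$ is a character times a unit on $P$. So $c(t,x)=\phi_\TT(t)$ for a homomorphism $\phi_\TT$. Since $\phi$ is dominant, $\phi_A$ is surjective, hence finite. Then $\phi_\TT$ is surjective too.
\end{proof}

We will use three known theorems. For the $\sigma$-decomposition $M=P_\sigma(M)+N_\sigma(M)$ and the numerical dimension $\kappa_\sigma$ we refer to~\cite{Nak04}. We write $\hat c_2$ for the orbifold second Chern class.

\begin{theorem}[{\cite{Gon11}}]\label{thm:gongyo}
Let $(X,\Delta)$ be a projective $\qq$-factorial dlt pair with rational coefficients and $\kappa_\sigma(K_X+\Delta)=0$. Then $\kappa(K_X+\Delta)=0$, and a $(K_X+\Delta)$-minimal model program ends with a $\qq$-factorial dlt pair $(X',\Delta')$ such that $K_{X'}+\Delta'\sim_\qq0$.
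\end{theorem}

\begin{theorem}[{\cite[Lemma 6.5]{KMM94}, \cite{LT18}; see also~\cite{GKP16,GKP22}}]\label{thm:LT}
Let $X$ be a projective klt variety of dimension $n\geq2$ and $H$ an ample divisor. Let $\cE$ be an $H$-semistable reflexive sheaf with trivial determinant. Then $\hat c_2(\cE)\cdot H^{n-2}\geq0$. If equality holds, the reflexive pull-back of $\cE$ to some finite quasi-\'etale cover of $X$ is locally free and flat.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{DL22}}]\label{thm:DL}
Let $X$ be a projective manifold and $D$ a reduced simple normal crossing divisor with $-(K_X+D)$ nef. Assume that $T_X(-\log D)$ is trivial on the normalization of every rational curve. Then there is a smooth fibration $X\to S$ onto a projective manifold such that $(X,D)\to S$ is analytically locally trivial, with fiber a toric variety with its toric boundary.
\end{theorem}

\section{Invariant pluricanonical forms}

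In this section we construct a pluricanonical form that $f$ preserves up to a scalar. We use it to reduce to the case of a reduced boundary.

\begin{proposition}\label{prop:kappa}
Let $(X,\Delta)$ be a log smooth pair with an expanding pseudo-endomorphism $f$. Then $\kappa_\sigma(K_X+\Delta)=0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:standard}, the pair is log canonical with rational coefficients. Put $M:=K_X+\Delta$ and $d:=\deg f$.

Let $h\colon(Z,\Gamma)\to(X,\Delta)$ be a pseudo-cover that is a morphism, with $Z$ smooth. Write $K_Z+\Gamma=h^*M+R_h$. By~\eqref{eq:RH},
\[
\coeff_E(R_h)=e_h(E)\big(a_{h[E]}(X,\Delta)-w(h[E])\big).
\]
This is zero if $h[E]$ lies on $X$, and nonnegative otherwise. So $R_h\geq0$ and $h_*R_h=0$.

Fix $m$, and choose a resolution $b\colon(Z,\Gamma)\to(X,\Delta)$ such that $g=f^m\circ b$ is a morphism. Both $b$ and $g$ are pseudo-covers, so
\begin{equation}\label{eq:two}
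g^*M+R_g\sim_\qq K_Z+\Gamma\sim_\qq b^*M+R_b.
\end{equation}
Applying $d^{-m}g_*$, we obtain
\[
M\equiv M_m+N_m,\qquad M_m:=d^{-m}f^m_*M,\qquad N_m:=d^{-m}g_*R_b\geq0.
\]
By Lemma~\ref{lem:exp}(1), the class of $M_m$ tends to zero. Hence $M$ is pseudo-effective.

We claim that $N_m\leq N_\sigma(M)$. Let $E'$ be a prime divisor on $X$, and let $E$ be a prime divisor on $Z$ with $g(E)=E'$. Since $R_b$ is effective and $b$-exceptional, the right side of~\eqref{eq:two} gives $\coeff_E(R_b)\leq\sigma_E(K_Z+\Gamma)$; see~\cite[III.5.14]{Nak04}. Next, pull back by $g$ the effective divisors $\qq$-linearly equivalent to $M+tH$, where $H$ is ample, and let $t\to0$. As $E$ is not a component of $R_g$, the left side of~\eqref{eq:two} gives $\sigma_E(K_Z+\Gamma)\leq e_g(E)\sigma_{E'}(M)$. Summing over $E$, we get
\[
\coeff_{E'}(g_*R_b)\leq\sum_E\deg(E/E')\,e_g(E)\,\sigma_{E'}(M)=d^m\sigma_{E'}(M).
\]
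This proves the claim. It follows that
\[
0\leq P_\sigma(M)\cdot H^{n-1}\leq(M-N_m)\cdot H^{n-1}=M_m\cdot H^{n-1}\longrightarrow0.
\]
Thus $P_\sigma(M)\equiv0$, which means that $\kappa_\sigma(M)=0$ by~\cite[V.1.12]{Nak04}.
\end{proof}

\begin{proposition}\label{prop:form}
Let $f$ be an expanding pseudo-endomorphism of a pair $(X,\Delta)$. There is a nonzero rational pluricanonical form $\omega$ on $X$ such that:
\begin{enumerate}
\item $f^*\omega=c\,\omega$ for some $c\in\cc^*$,
\item $\ell_E(\omega)\geq0$ for every prime divisor $E$ over $X$, and
\item $\ell_E(\omega)=w(E)$ for every interior divisor $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $(X,\Delta)$ is log smooth. By Proposition~\ref{prop:kappa} and Theorem~\ref{thm:gongyo}, there is $r>0$ such that $r\Delta$ is integral and $H^0(X,r(K_X+\Delta))$ is spanned by one form $\omega$. Since $a_E(X,\Delta)\geq w(E)$, a nonzero $r$-canonical form $\eta$ lies in this space if and only if $\ell_E(\eta)\geq w(E)$ for all $E$ over $X$. This gives (2). By~\eqref{eq:RH}, the condition is preserved by $f^*$, which gives (1).

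By (1) and~\eqref{eq:RH}, we have
\[
\ell_E(\omega)-w(E)=e_f(E)\big(\ell_{f[E]}(\omega)-w(f[E])\big).
\]
So the finite set of interior divisors with $\ell_E(\omega)>w(E)$ is closed under taking preimages. It is empty by Lemma~\ref{lem:standard}.
\end{proof}

\begin{corollary}\label{cor:index}
Let $f$ be an expanding pseudo-endomorphism of $(X,\Delta)$. There is a pseudo-cover $(X_1,D_1)\to(X,\Delta)$, with $(X_1,D_1)$ log smooth and $D_1$ reduced, such that $f$ lifts to an expanding pseudo-endomorphism of $(X_1,D_1)$. Moreover, the conclusion of Proposition~\ref{prop:form} holds on $X_1$ for a rational $n$-form.
\end{corollary}

\begin{proof}
Write the form of Proposition~\ref{prop:form} as $\omega=u\,\eta^{\otimes r}$, where $\eta$ is a rational $n$-form and $u\in\sK:=\cc(X)$. Let $v$ be an $r$-th root of $u$, and put $\sL:=\sK(v)$. For an interior divisor $E$, condition (3) gives $\ord_E(u)\equiv r/m_E\pmod r$. So $\sL/\sK$ has ramification index $m_E$ over $E$. Therefore the normalization of $X$ in $\sL$, with the reduced preimage of $\lfloor\Delta\rfloor$, is a crepant cover of $(X,\Delta)$. Let $(X_1,D_1)$ be a log resolution of it.

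Write $f^*\eta=J\eta$ with $J\in\sK$. Then $f^*u=c\,u/J^r$, and all $r$-th roots of this element lie in $\sL$. So $f^*$ extends to $\sL$, which gives the lift. The form $v\eta$ has the required properties by~\eqref{eq:RH}.
\end{proof}

\section{Flatness of the logarithmic cotangent sheaf}

In this section we construct the torus bundle.

\begin{theorem}\label{thm:cover}
Let $(X,\Delta)$ be a pair with an expanding pseudo-endomorphism $f$. Then there is a pseudo-cover $P\dashrightarrow(X,\Delta)$ from a torus bundle.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:index}, we may assume that the pair is log smooth, that $\Delta=D$ is reduced, and that the form $\omega$ of Proposition~\ref{prop:form} is an $n$-form. Then $\omega\in H^0(X,K_X+D)$. Put $d:=\deg f$.

\medskip\noindent\emph{Step 1: the minimal model.}
Proposition~\ref{prop:kappa} and Theorem~\ref{thm:gongyo} give a minimal model $\psi\colon(X,D)\dashrightarrow(X',D')$. The variety $X'$ is klt. Since $K_{X'}+D'\sim_\qq0$, the section $\omega$ of $K_{X'}+D'$ has no zeros. So $K_{X'}+D'\sim0$, and $a_E(X',D')=\ell_E(\omega)$ for all $E$.

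The log discrepancy of a divisor contracted by $\psi$ increases strictly. An interior divisor has log discrepancy one for both pairs, so it is not contracted. Hence $\psi$ is a pseudo-isomorphism. Let $\cE:=\Omega^{[1]}_{X'}(\log D')$. This reflexive sheaf has trivial determinant.

\medskip\noindent\emph{Step 2: comparison of pull-backs.}
Fix $m$. Let $g\colon Z\to X'$ be the normalization of $X'$ in the field extension defined by $\psi\circ f^m$. Then $g$ is finite of degree $d^m$, and $g=\psi\circ f^m\circ b$ for a birational map $b\colon Z\dashrightarrow X$. We claim that
\begin{equation}\label{eq:lattice}
g^*\cE=b^*\Omega^1_X(\log D)
\end{equation}
at the generic point of every prime divisor $E\subset Z$, as subsheaves of the sheaf of rational $1$-forms.

Suppose that $g(E)\not\subset D'$. Viewed as a divisor over $(X,D)$, the divisor $E$ has weight $e_g(E)$. All weights are $0$ or $1$. So $e_g(E)=1$, and $E$ is a divisor on $X$ that is not contained in $D$. Both sides of~\eqref{eq:lattice} then equal $\Omega^1_Z$.

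Suppose that $g(E)\subset D'$. Then the left side is $\Omega^1_Z(\log E)$, and its determinant is generated by $g^*\omega=c^mb^*\omega$. The right side is contained in $\Omega^1_Z(\log E)$, and its determinant contains $b^*\omega$. So the two sides agree, and the claim follows.

Choose very ample divisors $H$ on $X$ and $H'$ on $X'$, independent of $m$, such that $\Omega^1_X(\log D)\otimes\cO_X(H)$ is globally generated. Let $L$ be the Weil divisor $b^*H$ on $Z$. By~\eqref{eq:lattice}, there is an open set $Z^\circ\subset Z$, with complement of codimension at least two, on which $b$ is a morphism and $g^*\cE\otimes\cO_Z(L)$ is a globally generated vector bundle. Since $\psi$ extracts no divisor, $g_*L=\psi_*f^m_*H$. So Lemma~\ref{lem:exp}(1) gives
\[
\epsilon_m:=d^{-m}\,L\cdot(g^*H')^{n-1}\longrightarrow0.
\]

\medskip\noindent\emph{Step 3: semistability.}
Let $\mathcal{Q}$ be a torsion-free quotient of $\cE$ of rank $s$. By Step 2, the class $g^*c_1(\mathcal{Q})+sL$ is effective. Hence $c_1(\mathcal{Q})\cdot H'^{\,n-1}\geq-s\epsilon_m$ for all $m$. So $\cE$ is $H'$-semistable.

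\medskip\noindent\emph{Step 4: the second Chern class.}
Assume that $n\geq2$, and fix $m$. Let $S\subset X'$ be the intersection of $n-2$ general members of $|H'|$. Then $S$ has quotient singularities. Moreover, $g^{-1}(S)$ is irreducible and has only finitely many points outside $Z^\circ$.

Choose a finite cover $\gamma\colon\hat S\to S$ by a normal surface that factors through $g^{-1}(S)$ and, locally, through smooth orbifold charts of $S$. Let $\delta$ be its degree. The reflexive pull-back $\hat\cE$ of $\cE$ to $\hat S$ is locally free with trivial determinant, and
\[
c_2(\hat\cE)=\delta\,\hat c_2(\cE)\cdot H'^{\,n-2}.
\]
The divisor $L|_{Z^\circ}$ pulls back to a Weil divisor class $\hat L$ on $\hat S$ with $\hat L\cdot\gamma^*H'=\delta\epsilon_m$. The sheaf $\hat\cE\otimes\cO_{\hat S}(\hat L)$ is generated by global sections outside a finite set.

Let $\rho\colon T\to\hat S$ be a resolution. Put $\cE_T:=\rho^*\hat\cE$, and let $L_T$ be Mumford's numerical pull-back of $\hat L$. We claim that the $\qq$-twisted bundle $\cE_T\langle L_T\rangle$ is nef. On a $\rho$-exceptional curve, $\cE_T$ is trivial and $L_T$ has degree zero. Let $C$ be any other curve. Numerical pull-back preserves effectivity, so sections of $\hat\cE\otimes\cO_{\hat S}(\hat L)$ pull back to sections of $\cE_T(\lfloor L_T\rfloor)$. Hence $\cE_T(\lfloor L_T\rfloor)|_C$ is generically generated, and therefore nef. The fractional part of $L_T$ is effective and exceptional, so it has nonnegative degree on $C$. This proves the claim.

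Let $\xi$ be the tautological class on the $(n+1)$-dimensional variety $\pp(\cE_T)$. Since $c_1(\cE_T)=0$, nefness gives
\[
0\leq(\xi+L_T)^{n+1}=-c_2(\cE_T)+\binom{n+1}{2}L_T^2.
\]
By the Hodge index theorem, $L_T^2\leq(\delta\epsilon_m)^2/(\delta H'^{\,n})\leq\delta\epsilon_m^2$. Thus
\[
\hat c_2(\cE)\cdot H'^{\,n-2}\leq\binom{n+1}{2}\epsilon_m^2.
\]
Letting $m\to\infty$, we get $\hat c_2(\cE)\cdot H'^{\,n-2}\leq0$.

\medskip\noindent\emph{Step 5: the torus bundle.}
By Theorem~\ref{thm:LT}, there is a finite quasi-\'etale cover $(X'',D'')\to(X',D')$ such that $T_{X''}(-\log D'')$ is locally free and flat. For $n=1$ this holds on $X'$ itself.

Let $\mu\colon(\tilde X,\tilde D)\to(X'',D'')$ be a functorial log resolution. Logarithmic vector fields lift to it~\cite[Corollary 4.7]{GKK10}, so there is an inclusion
\[
\mu^*T_{X''}(-\log D'')\subset T_{\tilde X}(-\log\tilde D).
\]
Its determinant is the section of $-(K_{\tilde X}+\tilde D)$ inverse to the pull-back of $\omega$. That pull-back is a section of $K_{\tilde X}+\tilde D$, by Proposition~\ref{prop:form}(2) and~\eqref{eq:RH}. So neither section vanishes anywhere, and the inclusion is an equality. Thus $T_{\tilde X}(-\log\tilde D)$ is flat and $K_{\tilde X}+\tilde D\sim0$.

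Flat bundles on $\pp^1$ are trivial, so Theorem~\ref{thm:DL} applies. It gives a locally trivial family of toric pairs $(\tilde X,\tilde D)\to A$ over a projective manifold. The automorphism group of a projective toric pair has the torus $\TT$ as a subgroup of finite index. So, after a finite \'etale base change, $P:=\tilde X\setminus\tilde D$ is a principal $\TT$-bundle over $A$. It is algebraic by GAGA.

The relative logarithmic tangent bundle is now trivial. Hence the rational Chern classes of $A$ pull back to those of the flat bundle $T_{\tilde X}(-\log\tilde D)$, so they vanish. By Yau's theorem~\cite{Yau77}, after a further finite \'etale base change $A$ is an abelian variety. Every map used in the construction is a pseudo-cover, so the proof is complete.
\end{proof}

\section{Compactifications of torus bundles}

In this section we describe the log Calabi--Yau pairs that are pseudo-isomorphic to a torus bundle $p\colon P\to A$. No dynamics is involved.

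Let $\omega_P$ be the product of a nonzero holomorphic top form on $A$ with the invariant volume form on the fibers. For a smooth projective toric variety $F_0$ with torus $\TT$, put $Q_0:=P\times^\TT F_0$ and $D_0:=Q_0\setminus P$. Then $\omega_P$ generates $\cO(K_{Q_0}+D_0)$. So a pluricanonical form $\eta$ on $P$ with $\ell_E(\eta)\geq0$ for all $E$ is a constant multiple of a power of $\omega_P$.

\begin{theorem}\label{thm:compact}
Let $(Y,B)$ be a pair with a pseudo-isomorphism $P\dashrightarrow(Y,B)$. Assume that $\ell_E(\omega_P)=0$ for every component $E$ of $B$. Then $P\dashrightarrow Y$ is an open immersion, and the action of $\TT$ extends to $Y$. The normalized graph of $Y\dashrightarrow A$ is $P\times^\TT F$ for a projective toric variety $F$.
\end{theorem}

\begin{proof}
The components $B_i$ of $B$ are log canonical places of the log smooth pair $(Q_0,D_0)$. So they are monomial valuations along strata of $D_0$. The strata are $\TT$-invariant and dominate $A$. Hence each $\ord_{B_i}$ is $\TT$-invariant and trivial on $\cc(A)^*$.

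Let $H$ be a very ample divisor on $Y$ whose section ring is generated in degree one. The prime divisors on $Y$ other than the $B_i$ are exactly the prime divisors on $P$. The map ${\rm Pic}(A)\to{\rm Pic}(P)$ is surjective, so we may assume that $H=p^*H_A+\sum b_iB_i$ for a divisor $H_A$ on $A$. Write $p_*\cO_P=\bigoplus_uL_u$, where $u$ runs over the characters of $\TT$. Then
\[
V_m:=H^0(Y,mH)\subset\bigoplus_uH^0\big(A,L_u(mH_A)\big)
\]
is the subspace defined by the conditions $\ord_{B_i}\geq-mb_i$.

This subspace is $\TT$-stable. So $\TT$ acts linearly on $\pp(V_1)$ preserving $Y$, and this action extends the one on $P$. Moreover, each $\ord_{B_i}$ is constant on the nonzero elements of a weight space. Hence
\[
V_m=\bigoplus_{u\in\Lambda_m}H^0\big(A,L_u(mH_A)\big)
\]
for a finite set $\Lambda_m$ of characters, where all the summands are nonzero. By the choice of $H$, the set $\Lambda_m$ is the $m$-fold sum of $\Lambda_1$.

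Let $\square$ be the convex hull of $\Lambda_1$. It has full dimension, because $\TT$ acts faithfully on $Y$. Let $F$ be its toric variety. Then
\[
Q:=P\times^\TT F={\rm Proj}_A\bigoplus_{m\geq0}\ \bigoplus_{u\in m\square}L_u(mH_A),
\]
and $V_2\subset H^0(Q,\cO_Q(2))$. Twice an effective divisor on an abelian variety is base point free. So $L_{2u}(2H_A)$ is globally generated for every $u\in\Lambda_1$, and all its sections belong to $V_2$. Taking for $u$ the vertices of $\square$, we see that $V_2$ has no base point on $Q$. Therefore $Q\dashrightarrow Y$ is a birational morphism $\mu$ with $\mu^*\cO_Y(2H)=\cO_Q(2)$. Since $\cO_Q(2)$ is ample over $A$, the map $Q\to Y\times A$ is finite. Thus $Q$ is the normalized graph.

By Zariski's main theorem, it remains to show that no curve $C\subset Q$ that meets $P$ is contracted by $\mu$. Suppose that $C$ is such a curve. Its image $C_A\subset A$ is a curve. For $u\in\Lambda_1$, the morphism defined by $|L_{2u}(2H_A)|$ contracts $C_A$, so $L_u(H_A)\cdot C_A=0$. It follows that $L_u(mH_A)$ has degree zero on every translate of $C_A$, for all $m$ and all $u\in\Lambda_m$.

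Every element of $\cc(A)=\cc(Y)^\TT$ is a quotient of two elements of the same weight in some $V_m$. So every rational function on $A$ is constant on a general translate of $C_A$. This is impossible.
\end{proof}

\section{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The coefficients are standard by Lemma~\ref{lem:standard}. Theorem~\ref{thm:cover} gives a pseudo-cover $P_1\dashrightarrow(X,\Delta)$ from a torus bundle. Put $\sK:=\cc(X)$ and $\sL_1:=\cc(P_1)\subset\overline{\sK}$. We first enlarge $\sL_1$ so that all pseudo-endomorphisms lift.

Call a finite extension of $\sK$ \emph{admissible} if, for each interior divisor $E$, all its ramification indices over $E$ divide $m_E$. By Abhyankar's lemma, a compositum of admissible extensions is admissible. For $\sL_1$, all these indices equal $m_E$. So an admissible extension that contains $\sL_1$ is unramified over the prime divisors of $P_1$. By purity of the branch locus and Lemma~\ref{lem:bundle}(1), it is the function field of a torus bundle that is finite and \'etale over $P_1$.

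Put $s:=[\sL_1:\sK]$. As $\sL$ ranges over the admissible extensions of degree at most $s$, there are finitely many fields $\sL\sL_1$, since $\pi_1(P_1)$ is finitely generated. So there are finitely many such $\sL$. Their compositum $\sL_2$ is admissible and Galois over $\sK$, and it contains $\sL_1$. Let $P_2\to A_2$ be the corresponding torus bundle, with torus $\TT_2$, and put $G_2:={\rm Gal}(\sL_2/\sK)$.

Let $h$ be any pseudo-endomorphism of $(X,\Delta)$. Extend $h^*$ to an embedding $\sigma$ of $\overline{\sK}$ into itself. Let $\sL$ be admissible of degree at most $s$. By Abhyankar's lemma, the ramification indices of $\sK\sigma(\sL)/\sK$ over an interior divisor $E$ have the form $e/\gcd(e,e_h(E))$, where $e$ divides $m_{h[E]}=e_h(E)m_E$. So they divide $m_E$, and $\sK\sigma(\sL)$ is admissible of degree at most $s$. Therefore $\sigma(\sL_2)\subset\sL_2$, and $h$ lifts to a pseudo-endomorphism $h_2$ of $P_2$. By Lemma~\ref{lem:bundle}(2), the map $h_2$ and the elements of $G_2$ are affine.

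We now shrink the group. Let $G_0\leqslant G_2$ be the kernel of the action on $H_1(\TT_2,\qq)\oplus H_1(A_2,\qq)$. Its elements commute with $\TT_2$ and act on $A_2$ by translations. Those that act trivially on $A_2$ are given by morphisms $A_2\to\TT_2$, so they are elements of $\TT_2$. Hence $G_0$ acts freely, and $P:=P_2/G_0$ is a torus bundle. Its torus $\TT$ and its base $A$ are isogenous to $\TT_2$ and $A_2$. The group $G:=G_2/G_0$ acts faithfully on $H_1(\TT,\zz)\oplus H_1(A,\zz)$, a lattice of rank at most $2n$. By Minkowski's lemma, $G$ embeds in ${\rm GL}_{2n}(\mathbb{F}_3)$. So $|G|\leq3^{4n^2}$.

For $\gamma\in G_2$, both $h_2\circ\gamma$ and $h_2$ lift $h$. So $h_2\circ\gamma=\gamma'\circ h_2$ for some $\gamma'\in G_2$. The map $h_2$ acts invertibly on $H_1(\TT_2,\qq)\oplus H_1(A_2,\qq)$, so $\gamma\in G_0$ implies $\gamma'\in G_0$. Thus $h_2$ descends to an affine endomorphism of $P$.

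Finally, $P\dashrightarrow(X,\Delta)$ is a Galois pseudo-cover with group $G$. This means that the prime divisors of $P/G$ are exactly the interior divisors $E$ of $(X,\Delta)$, and that $P\to P/G$ has ramification index $m_E$ over $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\omega$ be the $r$-canonical form of Proposition~\ref{prop:form}. On $X$ we have
\[
{\rm div}(\omega)+r\Delta=r\sum_{E\subset\lfloor\Delta\rfloor}\ell_E(\omega)\,E\geq0.
\]
We claim that this divisor is zero. This is clear if $K_X+\Delta\equiv0$. If $f$ is a morphism, then it is finite, so taking preimages permutes the components of $\lfloor\Delta\rfloor$. Each component $E$ is then its own only preimage under some $f^s$. By~\eqref{eq:RH} we have $\ell_E(\omega)=e_{f^s}(E)\ell_E(\omega)$, and Lemma~\ref{lem:exp}(2) gives $\ell_E(\omega)=0$. This proves the claim.

It follows that $r(K_X+\Delta)\sim0$ and that $a_E(X,\Delta)=\ell_E(\omega)\geq0$ for all $E$. So $(X,\Delta)$ is log Calabi--Yau.

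Take $P$ and $G$ from Theorem~\ref{thm2}, so that (2) holds. Let $Y$ be the normalization of $X$ in $\cc(P)$, and let $B$ be the reduced preimage of $\lfloor\Delta\rfloor$. Then $(Y,B)\to(X,\Delta)$ is crepant and Galois with group $G$, and $(Y,B)$ is pseudo-isomorphic to $P$. The pull-back of $\omega$ is a constant multiple of $\omega_P^{\otimes r}$. So $\ell_E(\omega_P)=0$ for every component $E$ of $B$. Theorem~\ref{thm:compact} now gives (1) and the first assertion of (3). If $Y$ is of klt type, then $Y\dashrightarrow A$ is a morphism by~\cite{HM07}, so $Y$ equals its graph.

For (4), choose a klt pair $(X,\Theta)$ with $-(K_X+\Theta)$ ample. The cover $Y\to X$ is branched in codimension one only along the reduced divisor $\Delta$. So for small $\epsilon>0$, the log pull-back of $(X,(1-\epsilon)\Delta+\epsilon\Theta)$ to $Y$ has effective boundary. It is a klt log Fano pair. Hence $Y$ is rationally connected~\cite{HM07}. Therefore $A$ is a point, and $(Y,B)$ is toric by (1).
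\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
Apply Theorem~\ref{thm2} to $U$, and let $V$ be the normalization of $U$ in $\cc(P)$. By purity, $V\to U$ is \'etale and Galois with group $G$. The map $f$ lifts to expanding finite \'etale endomorphisms $f_V$ and $f_P$. They are conjugate under the birational map $\iota\colon P\dashrightarrow V$.

Let $x\in P$. Since $f_V$ is finite and $P$ is normal, $\iota$ is defined at $x$ if and only if $f_V\circ\iota=\iota\circ f_P$ is. Since $f_P$ is \'etale, this holds if and only if $\iota$ is defined at $f_P(x)$. So the indeterminacy locus of $\iota$ is its own preimage, and it is empty by Lemma~\ref{lem:exp}(3). The same argument applies to $\iota^{-1}$. Hence $V\simeq P$.
\end{proof}

\section{Examples and Questions}

We start with maps to which the earlier results do not apply.

\begin{example}\label{ex:monomial}
Let $\Delta$ be the sum of the coordinate lines in $\pp^2$. The isogeny $f(x,y)=(x^2y^{-1},xy^2)$ of $\mathbb{G}_m^2$ is a pseudo-endomorphism of $(\pp^2,\Delta)$. It has $\deg f=5$ and $\lambda_1(f)=\sqrt5$, so it is expanding. Its matrix rotates the plane by an irrational multiple of $\pi$. So no iterate of $f$ is a morphism on any toric compactification; see~\cite{Fav03}.

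More generally, by~\cite{DN11,FW12}, an affine endomorphism $\phi$ of a torus bundle is expanding exactly when all its eigenvalues on $H_1(\TT,\cc)\oplus H_1(A,\cc)$ have modulus greater than one. If $G$ is a finite group of affine automorphisms with $\phi\circ G\subset G\circ\phi$, then $\phi$ descends to a pseudo-endomorphism of the quotient pair. So Theorem~\ref{thm2} describes all expanding pseudo-endomorphisms.
\end{example}

The next example, from~\cite[\S 6]{MYY24a}, shows that $Y$ need not be a toric bundle.

\begin{example}
Let $L$ be a symmetric very ample line bundle on an elliptic curve $A$, and let $P$ be the associated $\mathbb{G}_m$-bundle. Since $[2]^*L\simeq L^{\otimes4}$, multiplication by two lifts to an affine endomorphism of $P$. It extends to a polarized endomorphism of $(Y,B)$, where $Y$ is the projective cone over $(A,L)$ and $B$ is the section at infinity. The toric bundle of Theorem~\ref{thm1}(3) is the blow-up of the vertex.
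\end{example}

We now check that the hypotheses on $f$ are needed. Under the conclusion of Theorem~\ref{thm2}, if $X$ is smooth and $\Delta$ is reduced, then $\pi_1(X\setminus\Delta)$ contains $\pi_1(P)$. This is a nilpotent group of Hirsch length at least $n$.

\begin{example}\label{ex:sharp}
Let $C\subset\pp^2$ be a smooth cubic. On the product of $(\pp^1,\{0\}+\{\infty\})$ and $(\pp^2,C)$, the endomorphism $(z,x)\mapsto(z^2,x)$ is crepant and has $\lambda_2=\deg=2$. The fundamental group of the complement of the boundary is $\zz\times\zz/3$. So the inequality $\lambda_{n-1}(f)<\deg f$ must be strict.

Next, let $X$ be the Kummer K3 surface of an abelian surface, and let $f$ be induced by multiplication by three. Then $f$ is expanding. With $\Delta=0$, the identity in Definition~\ref{def:pseudo} holds for every divisor on $X$. But $X$ is simply connected. So the identity must also be imposed on exceptional divisors.
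\end{example}

The last example answers the second question of~\cite[\S 6]{MYY24a}.

\begin{example}\label{ex:ico}
Let the binary icosahedral group $I\leqslant{\rm SL}_2(\cc)$ act on the first two coordinates of $\pp^2$, and put $X:=\pp^2/I$. This is a klt del Pezzo surface of Picard rank one. Composing a finite morphism $X\to\pp^2$ with the quotient map gives a polarized endomorphism of $X$; compare~\cite{KX09}. We claim that no pair $(X,\Delta)$ admits a polarized endomorphism.

An element of $I\setminus\{\pm1\}$ has isolated fixed points on $\pp^2$. So $\pp^2/\{\pm1\}\to X$ is a quasi-\'etale Galois cover with group $\mathfrak{A}_5$. Suppose that the claim fails, and take $P$ and $G$ from Theorem~\ref{thm2}. The cover pulls back to an \'etale cover of $P$. Since $\pi_1(P)$ is nilpotent, $G$ cannot be solvable.

Finite subgroups of ${\rm GL}_2(\zz)$ and of ${\rm GL}_1(\zz)\times{\rm GL}_2(\zz)$ are solvable. So $P=A$ is an abelian surface, and $G$ embeds in ${\rm GL}(T_0A)={\rm GL}_2(\cc)$. The derived subgroup of $G$ is then binary icosahedral. It contains an element with eigenvalues $\zeta$ and $\zeta^{-1}$, where $\zeta$ is a primitive fifth root of unity. The trace of this element on $H_1(A,\zz)$ is $2(\zeta+\zeta^{-1})$, which is not an integer. This contradiction proves the claim.
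\end{example}

Step 2 in the proof of Theorem~\ref{thm:cover} uses that no preimage of an interior divisor lies at infinity. We do not know whether this is automatic for morphisms of open varieties.

\begin{question}
Let $U$ be a smooth quasi-projective variety of nonnegative logarithmic Kodaira dimension. Is every expanding dominant morphism $U\to U$ finite in codimension one?
\end{question}

\end{document}
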